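\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\E{\mathcal E}
\def\O{\mathcal O}
\def\K{\mathcal K}
\def\D{\mathcal D}
\def\N{\underline{\mathcal N}}
\def\p{\partial}
\def\bp{\bar\partial}
\def\im{\sqrt{-1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\In}{in}

\begin{document}
\title{Singular Hermitian-Yang-Mills metrics and the Donaldson heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the leading asymptotics of an admissible Hermitian-Yang-Mills metric at a singular point of an arbitrary reflexive sheaf. Outside a thin horn, the metric agrees up to a factor $1+o(1)$ with a solution of Donaldson's heat flow on the semistable factors of an optimal algebraic tangent cone, taken at time $-\log|z|^2$. Every solution of the flow occurs in this way. If the sheaf is pulled back from a vector bundle on projective space, the metric is uniformly equivalent to the flow on the whole punctured ball. As an application we obtain sharp growth formulas involving iterated logarithms.
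\end{abstract}
\tableofcontents

\section{Introduction}

Let $\omega$ be a K\"ahler metric on the unit ball $B\subset\C^n$, $n\ge3$, and let $\E$ be a reflexive sheaf of rank $k$ on $B$ which is singular at $0$. Following Bando and Siu \cite{BS}, a smooth Hermitian metric $H$ on the locally free part of $\E$ is called \emph{admissible} if, locally on $B$,
\begin{enumerate}[(1)]
\item the mean curvature $K_H=\im\Lambda_\omega F_H$ is bounded;
\item the curvature $F_H$ of the Chern connection $A_H$ is square integrable.
\end{enumerate}
It is \emph{Hermitian-Yang-Mills} (HYM) if $K_H$ is a constant multiple of the identity. Such metrics are the canonical metrics of stable reflexive sheaves, and their connections form the boundary of moduli spaces of smooth HYM connections \cite{Tian}.

The tangent cone of $A_H$ at $0$ is understood through the work of Chen and Sun. In \cite{CS1} they treated the pull-back of a vector bundle $\underline\E$ on $\C\mathbb P^{n-1}$ whose Harder-Narasimhan-Seshadri graded sheaf is reflexive, and showed that the tangent cone is the HYM cone on that graded sheaf. They removed the reflexivity assumption in \cite{CS2}, introduced optimal algebraic tangent cones in \cite{CS3}, and identified the tangent cone for every reflexive sheaf in \cite{CS4}. When $\underline\E$ is a direct sum of stable bundles, Jacob, S\'a Earp and Walpuski \cite{JSW} proved polynomial convergence in a fixed holomorphic gauge; see also Yang \cite{Yang} for convergence rates modulo gauge.

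Our purpose is to describe the metric $H$ itself, in a fixed gauge. The tangent cone does not do this, since it usually lives on a different sheaf and sees the norm of a holomorphic section only up to a factor $|z|^{o(1)}$. We use the following conventions.
\begin{itemize}
\item We assume $K_H=0$. This is achieved by a smooth conformal factor equal to $1$ at the origin.
\item We put $r=|z|$, $t=-\log r^2$ and $m=n-1$. After a linear change of coordinates, $\omega=\omega_0+O(r)$ with $\omega_0=\im\p\bp r^2$.
\item $X=\C\mathbb P^{n-1}$ carries the metric $\omega_{FS}=\im\p\bp\log r^2$, and the slope is $\mu=c_1/\rk$. The maps $\pi:\C^n\setminus\{0\}\to X$ and $\iota:\C^n\setminus\{0\}\to\C^n$ are the natural ones.
\item For two metrics, $H\asymp G$ means $C^{-1}G\le H\le CG$, and $H\sim G$ means that the eigenvalues of $G^{-1}H$ tend to $1$ uniformly as $z\to0$.
\end{itemize}

A \emph{flow line} on a reflexive sheaf over $X$ is a smooth solution $h_t$, $t\geq T$, of Donaldson's heat equation \cite{D1}
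\begin{equation}\label{flow}
m\,h^{-1}\p_th=-K_h
\end{equation}
on the locally free part, such that $|K_{h_t}|$ is uniformly bounded and $h_T$ is uniformly equivalent to an admissible metric. Flow lines always exist, and on a vector bundle every smooth solution is one. The \emph{suspension} of a family $h_t$ is the metric
$$G(z)=(\pi^*h_t)(z),\qquad t=-\log|z|^2.$$
Our first result concerns the setting of \cite{CS1}, with no condition on the graded sheaf.

\begin{thm}\label{thm1}
Suppose $\E=\iota_*\pi^*\underline\E$ on $B$, where $\underline\E$ is any holomorphic vector bundle on $X$. Let $H$ be an admissible HYM metric on $\E$, and let $G$ be the suspension of any flow line $(h_t)_{t\ge0}$ on $\underline\E$. Then
$$H\asymp G\ \text{ on }B_{1/2}\setminus\{0\},\qquad\int_{B_{1/2}}r^{2-2n}|A_H-A_G|_\omega^2\,\omega^n<\infty.$$
\end{thm}

For general $\E$, let $p:\widehat B\to B$ be the blow-up of $0$, with exceptional divisor $D=X$. By \cite{CS3} there is an \emph{optimal extension} $\widehat\E$ of $\E|_{B\setminus\{0\}}$. This is a reflexive extension to $\widehat B$ such that the Harder-Narasimhan filtration $0=\underline\E_0\subset\cdots\subset\underline\E_l=\widehat\E|_D$ has slopes $\mu_1>\cdots>\mu_l$ with $\mu_1-\mu_l<1$. Put
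$$\N_j=(\underline\E_j/\underline\E_{j-1})^{**},\qquad\N=\bigoplus_j\N_j,\qquad\mathcal C=\pi^*\N.$$
By a flow line on $\N$ we always mean a direct sum of flow lines on the $\N_j$. Let $\underline\Sigma\subset X$ be the set, of codimension at least two, where $\bigoplus\underline\E_j/\underline\E_{j-1}$ is not locally free, and let
$$\Omega_\delta=\{0<r<r_0:\ \operatorname{dist}(\pi(z),\underline\Sigma)>r^\delta\}.$$
Here $r_0$ is small, and we shrink it freely. If $\underline\Sigma=\emptyset$, then $\Omega_\delta$ is a punctured ball.

A nonzero germ $s$ of $\E$ at $0$ is meromorphic as a section of $\widehat\E$, because $\E/p_*\widehat\E$ has finite length. Let $\nu$ be its order along $D$, and let $j$ be minimal such that its leading coefficient lies in $\underline\E_j(\nu)$. The image of this coefficient in $H^0(\N_j(\nu))$ is a homogeneous section $\In(s)$ of $\mathcal C$. We put $d(s)=\mu_j+\nu$.

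\begin{thm}\label{thm2}
Let $\E$ be any reflexive sheaf on $B$ and let $H$ be an admissible HYM metric on it. There are $\delta>0$ and a smooth bundle isomorphism $\Phi:\mathcal C\to\E$ over $\Omega_\delta$, constructed from the sheaf alone, such that the following hold on $\Omega_\delta$.
\begin{enumerate}[(1)]
\item The suspension $G$ of every flow line on $\N$ satisfies
$$\Phi^*H\asymp G,\qquad\int_{\Omega_\delta}r^{2-2n}|\Phi^*A_H-A_G|_\omega^2\,\omega^n<\infty.$$
\item There is a flow line on $\N$ whose suspension satisfies $\Phi^*H\sim G$.
\item Conversely, for every flow line on $\N$ there is an admissible HYM metric $H'$ on $\E$ near $0$ with $\Phi^*H'\sim G$.
\end{enumerate}
Moreover, for every nonzero germ $s$, the ratio of integrals over the full sphere
\begin{equation}\label{ratio}
\int_{\p B_r}|s|_H^2\ \Big/\int_{\p B_r}|\In(s)|_G^2
\end{equation}
stays between two positive constants in case (1), and tends to $1$ in case (2).
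\end{thm}

\begin{rmk}
\begin{itemize}
\item The singularity need not be isolated or homogeneous, and the tangent cone may have bubbling and non-isolated singularities. No neighborhood of the bubbling set of the flow is removed.
\item The integral estimates say that the rescalings of $A_H$ and $A_G$ approach each other in $L^2$. This explains why the sheaf found in \cite{CS1,CS2} is also the limit of the Yang-Mills flow \cite{Jacob,Sibley}. From the work of Chen and Sun our proofs use only the existence of $\widehat\E$.
\item In Theorem \ref{thm2} one cannot in general replace $\Omega_\delta$ by a punctured ball; see Example 3 in Section \ref{examples}.
\end{itemize}
\end{rmk}

Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP1} attach an \emph{iterated weight filtration} to a modular lattice of finite length with a positive mass function. It is increasing, and is labelled by finite real sequences $w$ in lexicographic order. It governs the heat flow on curves \cite{HKKP2} and, by a theorem of Lam \cite{Lam}, on semistable bundles with locally free graded sheaf. We show that it governs singularities too. Write
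$$\ell_w(t)=t^{w_1}(\log t)^{w_2}(\log\log t)^{w_3}\cdots.$$

\begin{thm}\label{thm3}
Suppose each $\N_j$ has a Seshadri filtration with locally free quotients. Let $F_\bullet\N_j$ be the iterated weight filtration of its lattice of subbundles of slope $\mu_j$, with the rank as mass. Choose a smooth splitting of this filtration, and smooth metrics $h_{j,w}$ on the summands. Then on $\Omega_\delta$
$$\Phi^*H\asymp\bigoplus_{j,w}r^{2\mu_j}\,\ell_w(t)\,\pi^*h_{j,w}.$$
For a nonzero germ $s$, let $w$ be minimal with $\In(s)\in\pi^*F_w\N_j$. Then
$$r^{1-2n}\int_{\p B_r}|s|_H^2\asymp r^{2d(s)}\,\ell_w(t).$$
\end{thm}

We now outline the proofs. Near a smooth tangent cone, slowly converging solutions of an elliptic problem are known to resemble a gradient flow \cite{AS,CH}. That perturbative approach is not available in the presence of bubbling. We use instead two observations. First, the mean curvature of a suspension is the divergence of $\nabla K_{h_t}$, which is square integrable in space and time by the energy identity of the flow. Second, the usual inequality for $\Delta\log\Tr(G^{-1}H)$, used in \cite{BS,JSW,CS1}, discards a positive term. This is the second fundamental form term of the Chern-Weil formula \cite{UY,Simpson}, and it absorbs an error in divergence form however far apart the two metrics are. Together these give uniform equivalence.

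To pass from $\asymp$ to $\sim$, we show that the asymptotic classes of flow lines and of HYM metrics lie in one finite dimensional vector space. Brouwer's fixed point theorem then shows that both fill out the same cone.

\section{Preliminaries}

We scale the Riemannian metric of a K\"ahler manifold so that $\Delta=\dv\nabla$ equals $\im\Lambda\p\bp$ on functions, where $\dv=-\nabla^*$. For a bundle valued form $\eta$ we then have $\im\Lambda\p\eta=2\dv\eta$ in type $(0,1)$, and $\im\Lambda\bp\eta=-2\dv\eta$ in type $(1,0)$. So a section $\phi$ of a Hermitian holomorphic bundle with mean curvature $K$ satisfies
\begin{equation}\label{KI}
K\phi=2\dv(\bp\phi-\p\phi),\qquad\Delta\phi=2\dv\bp\phi-\tfrac12K\phi.
\end{equation}

We view $\C^n\setminus\{0\}$ as the cylinder $\mathbb R_t\times S^{2n-1}$, with $r^{-2}$ times the flat metric. \emph{Unless a subscript says otherwise, norms, divergences and $L^p$ spaces on $\C^n\setminus\{0\}$ refer to this metric, and to a region where $t$ is large.} Let $S_\tau=\{t=\tau\}$ and $Z_\tau=\{\tau<t<\tau+1\}$, and put
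$$\D W=r^2\dv_{\omega_0}W=\dv W-mW(\p_t),\qquad L=\D\nabla,\qquad\K_G=r^2\im\Lambda_{\omega_0}F_G.$$

Let $\rho$ be a regularized distance to $\underline\Sigma$, with $\rho=1$ if $\underline\Sigma$ is empty. The set $\{\rho<\epsilon\}$ has volume $O(\epsilon^4)$. So the usual cut-off functions $\zeta$ at distance $\epsilon$ satisfy $\int_X|\nabla\zeta|^2+|\nabla^2\zeta|=O(\epsilon^2)$. Hence $\underline\Sigma$ is removable for bounded subsolutions of the Laplace and heat equations, and can be ignored when integrating an $L^2$ form by parts against a bounded section. The same applies to the singular set of a reflexive sheaf. On the cylinder we use a cut-off $\chi$ which is a function of $\rho/r^\delta$, is supported in $\Omega_\delta$, and satisfies
\begin{equation}\label{cutoff}
|\nabla\chi|\le Cr^{-\delta},\qquad|\nabla^2\chi|\le Cr^{-2\delta},\qquad\operatorname{Vol}(S_t\cap\{\chi\ne1\})\le Cr^{4\delta}.
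\end{equation}

\subsection{The heat flow and its suspension}

We rely on three known results.
\begin{itemize}
\item (Bando-Siu \cite{BS}) Every reflexive sheaf on $X$ has an admissible metric. Holomorphic sections are locally bounded in any admissible metric. Consequently two admissible metrics are locally uniformly equivalent, and a local generator of the determinant has norm bounded above and below.
\item (Li-Zhang-Zhang \cite[Theorem 1.1]{LZZ}) A semistable reflexive sheaf of slope $\mu$ on $X$ has, for each $\epsilon>0$, an admissible metric with $\sup|K-m\mu\Id|<\epsilon$.
\item (Simpson \cite[Propositions 2.2 and 6.6]{Simpson}) On a Zariski open subset of $X$, the trace-free heat equation has a solution for all time from any metric with bounded mean curvature, and the trace-free mean curvature stays uniformly bounded.
\end{itemize}
The determinant part of \eqref{flow} is a scalar heat equation on $X$ with bounded source. So any metric which has bounded mean curvature and is uniformly equivalent to an admissible one is the initial value of a flow line.

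Along a flow line we write $K=K_{h_t}$. Let $\nabla^X$ be the Chern connection of $h_t$, and let $\nabla_t=\p_t-\frac1{2m}K$ be the metric connection in the time direction.

\begin{lem}\label{flowfacts}
Let $h$ and $h'=h\kappa$ be flow lines on a reflexive sheaf over $X$.
\begin{enumerate}[(1)]
\item We have $m\nabla_tK=\Delta_XK$ and $\nabla^XK\in L^2(X\times[T,\infty))$. For each constant $\lambda$, $\sup_X|K-\lambda\Id|$ is nonincreasing.
\item There are endomorphisms $Q_\pm\ge0$ with
\begin{equation}\label{Q}
(\Delta_X-m\nabla_t)\kappa^{\pm1}=Q_\pm,\qquad\Tr Q_\pm\asymp|\nabla^X\kappa|^2,
\end{equation}
the constants depending only on bounds for $\kappa^{\pm1}$. The quantity $\sup_X\Tr(\kappa+\kappa^{-1})$ is finite and nonincreasing, and $\nabla^X\kappa\in L^2(X\times[T,\infty))$.
\item If the sheaf is semistable of slope $\mu$ and $h_*$ is admissible, then for each $\epsilon>0$
\begin{equation}\label{subexp}
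C_\epsilon^{-1}e^{-\epsilon t}h_*\le e^{\mu t}h_t\le C_\epsilon e^{\epsilon t}h_*.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
The evolution of $K$ follows by differentiating \eqref{flow}. It gives $(\Delta_X-m\p_t)|K-\lambda\Id|^2=2|\nabla^XK|^2$, and (1) follows by integration and the maximum principle. For (2) we have
\begin{equation}\label{KK}
K'-K=-2\dv_X(\kappa^{-1}\p\kappa),\qquad m\nabla_t\kappa=\kappa(K-K')+\tfrac12[K,\kappa].
\end{equation}
With \eqref{KI} this gives \eqref{Q}, where $Q_+=2\,\bp\kappa\cdot\kappa^{-1}\p\kappa$ and $Q_-=2\kappa^{-1}\p\kappa\cdot\kappa^{-1}\bp\kappa\,\kappa^{-1}$. Both $\kappa$ and $\kappa^{-1}$ are bounded on finite time intervals, so we may take traces and argue as in (1). For (3), by \cite{LZZ} and (1) some flow line satisfies $|K-m\mu\Id|<\epsilon$ for all time. Then \eqref{subexp} holds for this flow line, and by (2) for all others.
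\end{proof}

The same calculation shows that two HYM metrics $H$ and $H\psi$ on an open subset of $B$ satisfy
\begin{equation}\label{Qell}
\Delta_\omega\psi^{\pm1}=Q_\pm\ge0,\qquad\Tr Q_\pm\asymp|\nabla\psi|_\omega^2.
\end{equation}

\begin{lem}\label{susp}
The suspension of any smooth family $h_t$ satisfies
\begin{equation}\label{suspgen}
\K_G=K+m\,h^{-1}\p_th-\p_t(h^{-1}\p_th).
\end{equation}
For a flow line this becomes
\begin{equation}\label{twoforms}
\K_G=m^{-1}\dv(K\,dt)=m^{-2}\dv(\nabla^XK).
\end{equation}
\end{lem}
\begin{proof}
The connection form of $G$ is $h^{-1}\p_Xh+(h^{-1}\p_th)\,\p t$. The form $\p t$ is orthogonal to forms pulled back from $X$, and $\im\,\bp\p t=\pi^*\omega_{FS}$. Also $r^2\Lambda_{\omega_0}\pi^*=\pi^*\Lambda_{\omega_{FS}}$ and $r^2\im\Lambda_{\omega_0}(\p t\wedge\bp t)=1$. This gives \eqref{suspgen}. For a flow line the first two terms cancel, and $\p_tK=\nabla_tK=m^{-1}\Delta_XK$.
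\end{proof}

For a flow line, the connection form also shows that $A_G$ equals $\nabla^X$ in the horizontal directions and $\nabla_t$ in the direction $\p_t$. Along the generator $\xi$ of the action $z\mapsto e^{\im\theta}z$, and for horizontal unit vectors $v$, we have
\begin{equation}\label{xi}
\nabla_\xi=\p_\theta+\tfrac{\im}mK,\qquad|F_G(\p_t,v)|\le C|\nabla^XK|.
\end{equation}

\subsection{Algebraic tangent cones}

Here we construct $\Phi$. Put $\gamma=1/k!$, so that every $\mu_j$ and every $d(s)$ lies in $\gamma\mathbb Z$. Fix a generator $\Theta$ of $\det\E$ near $0$. It identifies $\det\widehat\E$ with $\O(-c_0D)$, where $c_0=c_1(\N)$. Restriction to $D$ identifies $\det\N$ with $\O(c_0)$, and this gives a generator $\Theta^0$ of $\det\mathcal C$.

\begin{lem}\label{wedge}
For nonzero germs $s_1,\dots,s_k$, write $\bigwedge s_a=f\Theta$ and $\bigwedge\In(s_a)=f^0\Theta^0$, and let $d=\sum d(s_a)$. Then $f^0$ is zero or a homogeneous polynomial of degree $d$, and $f=f^0+O(r^{d+\gamma})$.
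\end{lem}
\begin{proof}
Write $d(s_a)=\mu_{j(a)}+\nu_a$. Put $e_j=\#\{a:j(a)\le j\}-\rk\underline\E_j$ and $e=\max_je_j$. Since $e_l=0$, we have $e\ge0$. The leading coefficients of the $s_a$ span a space of dimension at most $k-e$ at a general point of $D$. Therefore
$$\operatorname{ord}_0f\ge c_0+\sum\nu_a+e,\qquad\text{while}\qquad d=c_0+\sum\nu_a+\sum_{j<l}(\mu_j-\mu_{j+1})e_j.$$
Suppose some $e_j\neq0$. Then $f^0=0$. The last sum is strictly less than $e$, because $\mu_1-\mu_l<1$, so $\operatorname{ord}_0f\ge d+\gamma$. If all $e_j$ vanish, the matrix of leading coefficients is block triangular, and $f^0$ is the part of $f$ of degree $d=c_0+\sum\nu_a$.
\end{proof}

We say that $H$ has \emph{polynomial frames} on $\Omega_\delta$ if there is $N$ such that, for each $x\in\Omega_\delta$, the sheaf $\E$ has a holomorphic frame on the Euclidean ball $B(x,|x|^N)$ in which $|x|^N\le H\le|x|^{-N}$.

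\begin{prop}\label{Phi}
There are $\delta>0$ and a smooth isomorphism $\Phi:\mathcal C\to\E$ over $\Omega_\delta$ with the following properties. Let $H$ be any admissible metric on $\E$, and let $G$ be the suspension of a direct sum of families on the $\N_j$ satisfying \eqref{subexp}. Then on $\Omega_\delta$:
\begin{enumerate}[(1)]
\item $H$ has polynomial frames, and $r^NG\le\Phi^*H\le r^{-N}G$ for some $N$;
\item $|\Phi^{-1}\bp\Phi|_G\le Cr^{\gamma/2}$;
\item $|\Phi^{-1}s-\In(s)|_G\le C_sr^{d(s)+\gamma/2}$ near $0$, for each nonzero germ $s$.
\end{enumerate}
\end{prop}
\begin{proof}
For large $\nu$ each $\underline\E_j(\nu)$ is globally generated, and by relative Serre vanishing its sections extend to sections of $\widehat\E(-\nu D)$ near $D$. So there are germs $s_1,\dots,s_M$ whose initial terms generate $\mathcal C$ outside $\pi^{-1}\underline\Sigma$. Let $P:\O^M\to\E$ and $P_0:\O^M\to\mathcal C$ be the maps given by the $s_a$ and the $\In(s_a)$. Let $P_0^+$ be the orthogonal right inverse of $P_0$ for the metric $\operatorname{diag}(r^{2d(s_a)})$ on $\O^M$. We define
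$$\Phi=P\circ P_0^+.$$

Fix a small $\epsilon>0$, and write $O^*(r^a)$ for $O(r^{a-C\epsilon})$ with $C$ depending only on $k$. For each $k$-element subset $I$ of indices, let $f_I$ and $f_I^0$ be as in Lemma \ref{wedge}. The $f_I^0$ have no common zero on $X\setminus\underline\Sigma$. By the {\L}ojasiewicz inequality we can choose $\delta$ so that each $x\in\Omega_\delta$ has an $I$ with $|f_I^0(x/|x|)|\ge|x|^\epsilon$.

Rescale $z=|x|\zeta$, and divide $s_a$, $\In(s_a)$ and the $a$-th basis vector of $\O^M$ by $|x|^{d(s_a)}$. By Lemma \ref{wedge}, the rescaled wedge products are $f_J^0(\zeta)+O(|x|^\gamma)$ for $\E$ and $f_J^0(\zeta)$ for $\mathcal C$. On the ball $|\zeta-x/|x||<|x|^{2\epsilon}$, those with $J=I$ have modulus at least $|x|^\epsilon/2$. So the sections indexed by $I$ are frames of the two reflexive sheaves there.

By Cramer's rule, the entries of $P$ and $P_0$ in these frames are quotients of wedge products. Thus $P_0=O^*(1)$ and $P-P_0=O^*(r^\gamma)$. By Cauchy's estimate the same holds for first derivatives at $x$. Since $P_0$ contains an identity block, $P_0^+$ and its first derivatives are $O^*(1)$. Hence
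$$\Phi=\Id+(P-P_0)P_0^+=\Id+O^*(r^\gamma),\qquad\bp\Phi=O^*(r^\gamma).$$
In the same way, the coordinate vectors of $|x|^{-d(s)}s$ and $|x|^{-d(s)}\In(s)$ are $O^*(1)$ and differ by $O^*(r^\gamma)$.

By \eqref{subexp} and \cite{BS}, the frame vectors of $\mathcal C$ have $G$-norm $O^*(1)$, and $|\Theta^0|_G^{-1}=O^*(1)$. So the matrix of $G$ and its inverse are $O^*(1)$. This proves (2) and (3) for small $\epsilon$. Finally, $|s_a|_H\le C$ and $|\Theta|_H\asymp1$ before rescaling. So the matrix of $H$ and its inverse are bounded by a power of $|x|^{-1}$, which proves (1).
\end{proof}

\subsection{PDE estimates}

\begin{lem}\label{gauss}
Let $\phi$ be a nowhere zero smooth section of a Hermitian holomorphic bundle over a K\"ahler manifold. Put $e=\phi/|\phi|$ and $b=\bp\phi/|\phi|$. Let $\Pi$ be the orthogonal projection onto $\C e$, and let $\perp$ denote the component orthogonal to $e$. Then
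$$\Delta\log|\phi|^2=-\langle Ke,e\rangle+|\nabla\Pi|^2-4|b^\perp|^2+4\dv\operatorname{Re}\langle b,e\rangle.$$
\end{lem}
\begin{proof}
The line bundle $\C e$ has connection form
$$\vartheta=\langle\nabla e,e\rangle=(\p-\bp)\log|\phi|+\langle b,e\rangle-\overline{\langle b,e\rangle}.$$
So $\im\Lambda d\vartheta=-\Delta\log|\phi|^2+4\dv\operatorname{Re}\langle b,e\rangle$. By the Gauss equation this also equals $\langle Ke,e\rangle-2|(\p e)^\perp|^2+2|(\bp e)^\perp|^2$. Now use $(\bp e)^\perp=b^\perp$ and $|\nabla\Pi|^2=2|(\nabla e)^\perp|^2$.
\end{proof}

Let $H$ be an admissible HYM metric on $\E$. Price's monotonicity formula \cite[Propositions 5.1.1 and 5.1.2]{Tian} gives $\int_{B(x,\lambda)}|F_H|_\omega^2\,\omega^n\le C\lambda^{2n-4}$ for balls near $0$. Hence
\begin{equation}\label{morrey}
\int_{B(x,\lambda)}|F_H|_\omega\,\omega^n\le C\lambda^{2n-2}.
\end{equation}
Since $\omega=\omega_0+O(r)$, we have $|\K_H|\le Cr^3|F_H|_\omega$, and so $\K_H\in L^1$ on the cylinder. For pointwise estimates we need a little more.

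\begin{lem}\label{potential}
If $H$ has polynomial frames on $\Omega_\delta$, then for $x\in\Omega_\delta$
$$\int_{B(x,|x|/2)}|z-x|^{2-2n}|F_H|_\omega\,\omega^n\le C\,\big|\log|x|\big|.$$
\end{lem}
\begin{proof}
In this proof we use the metric $\omega$. Put $\lambda=|x|^N$, and let $a=H^{-1}\p H$ in the given frame. The HYM equation gives $|a|_H^2\le C\lambda^{-1}\Delta\Tr H$. So the average of $|a|_H^2$ on $B(x,\lambda/2)$ is at most $C\lambda^{-4}$.

View $a$ as a section of $T^*\otimes\operatorname{End}\E$, a bundle with bounded mean curvature. We have $\bp a=F_H$, so $\dv\bp a=0$ by the Bianchi identity. Then \eqref{KI} gives
$$\Delta|a|_H^2\ge c|F_H|^2-C|a|_H^2.$$
It follows that $|a|_H^2\le C\lambda^{-4}$ on $B(x,\lambda/4)$. Green's formula then gives $\int_{B(x,\lambda/8)}|z-x|^{2-2n}|F_H|^2\le C\lambda^{-4}$. By Cauchy-Schwarz, the ball $B(x,\lambda^2)$ contributes at most $C$ to the integral in the statement. The rest is covered by $O(|\log|x||)$ dyadic annuli, and each contributes at most $C$ by \eqref{morrey}.
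\end{proof}

\section{Proof of the main results}

\subsection{A comparison principle}

Let $H$ be an admissible HYM metric on $\E$. In this subsection $\underline\Sigma$ is any analytic subset of codimension at least two, possibly empty. Let $(\mathcal C,G)$ be any Hermitian holomorphic bundle on $\Omega_\delta$, with $G\in W^{2,q}_{loc}$ for all $q<\infty$, and let $\Phi:\mathcal C\to\E$ be a smooth isomorphism. Writing $\dagger$ for adjoints, put
$$g=\Phi^\dagger\Phi=G^{-1}\Phi^*H,\qquad\beta=\Phi^{-1}\bp\Phi.$$

\begin{prop}\label{comparison}
Assume (1) and (2) of Proposition \ref{Phi}. Assume also that $\K_G$ can be written as $\dv V+f$ in each of the following two ways:
\begin{enumerate}[(a)]
\item with $V\in L^2$, $V(\p_t)=0$ and $f\in L^1$;
\item with $V$ and $f$ bounded.
\end{enumerate}
Then on $\Omega_{\delta/n}$ both $g$ and $g^{-1}$ are bounded, and $\nabla\Phi\in L^2$. If in addition $\|g-\Id\|_{L^2(Z_\tau\cap\Omega_{\delta/n})}\to0$ as $\tau\to\infty$, then $\Phi^*H\sim G$ on $\Omega_{\delta/n}$.
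\end{prop}

\begin{proof}
\emph{Step 1: a scalar inequality.} Apply Lemma \ref{gauss}, for the metric $\omega_0$, to the section $\phi=(\Phi,\Phi^{-1})$ of $\operatorname{Hom}(\mathcal C,\E)\oplus\operatorname{Hom}(\E,\mathcal C)$. We have $|\phi|^2=\Tr(g+g^{-1})$ and $|\bp\phi|\le|\beta||\phi|$. Put
$$u=\log\frac{|\phi|^2}{2k},\qquad\Xi=\frac{g-g^{-1}}{|\phi|^2}.$$
Then $0\le u\le Ct$ and $|\Xi|\le1$. The endomorphisms $g^{\pm1}/|\phi|^2$ are partial traces of blocks of $\Pi$, so
\begin{equation}\label{Pi}
|\nabla(g^{\pm1}/|\phi|^2)|\le C|\nabla\Pi|.
\end{equation}
The lemma gives, for a form $W_0$ with $|W_0|\le4|\beta|$,
$$Lu\ge\Tr(\Xi\K_G)+|\nabla\Pi|^2-C|\K_H|-4|\beta|^2+\D W_0.$$
Suppose $\K_G=\dv V+f$, where we may take $V$ and $f$ self-adjoint. By \eqref{Pi},
$$\Tr(\Xi\K_G)\ge\dv\Tr(\Xi V)-\tfrac12|\nabla\Pi|^2-C(|V|^2+|f|).$$
Using $L(\chi u)=\chi Lu+2\D(u\nabla\chi)-uL\chi$, we obtain
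\begin{equation}\label{master}
\begin{aligned}
L(\chi u)\ge{}&\tfrac12\chi|\nabla\Pi|^2+\dv(\chi\Tr(\Xi V))+\D W-f_0\\
&-C\chi(|V|^2+|f|+|\K_H|)-C|\nabla\chi||V|,
\end{aligned}
\end{equation}
where $|W|+|f_0|\le Cr^{\gamma/2}+Ct(|\nabla\chi|+|\nabla^2\chi|)$. By \eqref{cutoff}, $\int_{S_t}|W|+|f_0|$ decays exponentially in $t$.

\emph{Step 2: the integral bound.} Use decomposition (a), and put
$$y=\int_{S_t}\chi u,\qquad v=y'-\int_{S_t}W(\p_t),\qquad I=\tfrac12\int_{S_t}\chi|\nabla\Pi|^2.$$
Integrate \eqref{master} over $S_t$. The divergence involving $V$ drops out, and we get $v'-mv\ge I-\varepsilon$ for an integrable function $\varepsilon(t)\geq0$. Since $0\le y\le Ct$, we have $\liminf_{t\to\infty}e^{-mt}v\le0$. Therefore
$$v(t)\le\int_t^\infty e^{-m(\tau-t)}(\varepsilon-I)(\tau)\,d\tau.$$
Integrating in $t$ and using $y\ge0$, we find
\begin{equation}\label{integral}
\sup y<\infty,\qquad\int\chi|\nabla\Pi|^2<\infty.
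\end{equation}

\emph{Step 3: the pointwise bound.} Now use decomposition (b). Let $x\in\Omega_{\delta/n}$ and $\lambda\le1/2$, and write $r=|x|$, $t=t(x)$. Integrate \eqref{master} against the nonnegative kernel which represents the difference between the mean of a function on $B(x,\lambda r)$ and its value at $x$. In the cylinder metric, this kernel is $O(\operatorname{dist}_x^{2-2n})$ and its gradient is $O(\operatorname{dist}_x^{1-2n})$.

The bounded terms contribute at most $C\lambda$. The term $\K_H$ contributes at most $Crt$, by Lemma \ref{potential}. The terms containing derivatives of $\chi$ have mass at most $Ctr^{2\delta}$, and lie at distance at least $cr^{\delta/n}$ from $x$. So they contribute at most $Ctr^{\delta/n}$. Altogether,
$$u(x)\le C\lambda^{-2n}\int_{t-2}^{t+2}y+C\lambda+o(1)\qquad(x\to0).$$
With $\lambda=1/2$, this bounds $g^{\pm1}$. The product of the two endomorphisms in \eqref{Pi} is $|\phi|^{-4}\Id$, so now $|\nabla g|\le C|\nabla\Pi|$. Since $\p g=\beta^\dagger g+\Phi^\dagger\p\Phi$, it follows from \eqref{integral} that $\nabla\Phi\in L^2$.

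Under the additional assumption we have $\int_{t-2}^{t+2}y\to0$, because $u\le Ct$ and $S_t\setminus\Omega_{\delta/n}$ has exponentially small volume. Letting first $x\to0$ and then $\lambda\to0$ gives $u\to0$ uniformly.
\end{proof}

For the suspension of a flow line, (a) and (b) hold with $f=0$, by \eqref{twoforms} and Lemma \ref{flowfacts}(1).

\subsection{Proof of Theorem \ref{thm1}}

We apply Proposition \ref{comparison} with $\underline\Sigma=\emptyset$, $\mathcal C=\E$ and $\Phi=\Id$. Only the polynomial bounds need checking. Global generators of $\underline\E(\nu)$, for large $\nu$, give homogeneous sections of $\E$. Near any $x\neq 0$, some $k$ of them have wedge product $f\Theta$ with $|f|\ge c|x|^N$ on $B(x,c|x|)$. These sections have bounded $H$-norm and $|\Theta|_H\asymp1$, so they form polynomial frames. Since $K$ is bounded, $e^{-Ct}h_0\le h_t\le e^{Ct}h_0$. So $G$ and its inverse are also polynomially bounded in these frames. The proposition gives the theorem near $0$, and on the remaining compact annulus there is nothing to prove. \qed

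\subsection{Proof of Theorem \ref{thm2}}

Part (1) follows from Lemma \ref{flowfacts}(3) and Propositions \ref{Phi} and \ref{comparison}, since $\Phi^*A_H-A_G=\Phi^{-1}\nabla\Phi$. From now on we write $\delta$ for $\delta/n$, and $\chi$ is the cut-off for this new value.

\subsubsection{Asymptotic classes}

Fix a reference flow line $h$ on $\N$ with $|K-m\mu_j\Id|\le\gamma/4$ on each $\N_j$. Let $G$ be its suspension.

Call a smooth homomorphism $\alpha$ between any of the bundles $(\mathcal C,G)$ and $(\E,H)$ \emph{tame} if it is bounded, $\nabla\alpha\in L^2$, and
\begin{equation}\label{tame}
\nabla_t\alpha=\dv U+f,\qquad U\in L^2,\quad f\in L^1,
\end{equation}
as distributions on its domain. By the Leibniz rule, sums, products, adjoints and bounded inverses of tame sections are tame. The function $\chi$ is tame by \eqref{cutoff}.

Let $\mathfrak S$ be the set of tame endomorphisms of $\mathcal C$ which come from block diagonal endomorphisms $\alpha(t)$ of $\bigoplus\N_j$ over $X\setminus\underline\Sigma$, defined for large $t$, and for which \eqref{tame} takes the form $\nabla_t\alpha=\dv_XU+f$. It is closed under the same operations.

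For $\alpha\in\mathfrak S$, the function $\int_X\Tr\alpha(t)$ has integrable derivative, so it converges. Hence
$$\|\alpha\|_\infty^2:=\lim_{t\to\infty}\int_X\Tr(\alpha\alpha^\dagger)$$
exists. Let $\mathfrak A$ be the real inner product space of self-adjoint elements of $\mathfrak S$, modulo those for which this limit is zero. Let $\mathfrak A_+$ be the set of classes of elements with $\alpha\ge c\Id$ for some $c>0$.

\begin{lem}
We have $\dim\mathfrak A\le k^2$.
\end{lem}
\begin{proof}
Let $\alpha^1,\dots,\alpha^q$ represent orthonormal classes. Choose times tending to infinity at which all $\|\nabla^X\alpha^i\|_{L^2(X)}$ tend to zero. By the Poincar\'e inequality, $\Tr(\alpha^i\alpha^j)\to\delta_{ij}/\operatorname{Vol}(X)$ in $L^2(X)$ along these times. So the $\alpha^i$ are linearly independent at some point.
\end{proof}

\begin{lem}\label{classflow}
For any flow line $h'=h\kappa$ on $\N$ we have $\kappa\in\mathfrak S$. Thus $h'$ has a class $[h']=[\kappa]\in\mathfrak A_+$.
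\end{lem}
\begin{proof}
By Lemma \ref{flowfacts}(2) we need only show that $\nabla_\xi\kappa$ and $\nabla_t\kappa$ are in $L^2$. By \eqref{xi} and \eqref{KK}, it suffices to treat $b=[K,\kappa]$ and $b=K'-K$. In both cases $b$ is bounded and $\nabla^Xb\in L^2$, by Lemma \ref{flowfacts} for $h$ and $h'$. Also $b=\dv_XU$ with $U\in L^2$, by \eqref{KI} and \eqref{KK}. So $\int|b|^2\le\int|U||\nabla^Xb|<\infty$.
\end{proof}

\begin{lem}\label{classHYM}
For any admissible HYM metric $H$ on $\E$ near $0$, the map $\Phi$ is tame on $\Omega_\delta$. Moreover there is a uniformly positive $\bar g\in\mathfrak S$ with $g-\bar g\in L^2(\Omega_\delta)$. Thus $H$ has a class $[H]=[\bar g]\in\mathfrak A_+$.
\end{lem}
\begin{proof}
By \eqref{KI},
$$L\Phi=2\D(\Phi\beta)+\tfrac12(\Phi\K_G-\K_H\Phi).$$
We know that $\Phi$ is bounded, $\nabla\Phi\in L^2$, $\K_H\in L^1$ and $\K_G=m^{-2}\dv\nabla^XK$. So
\begin{equation}\label{Lform}
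L\Phi=\dv U+\D W+f,\qquad U\in L^2\text{ horizontal},\quad W\in L^1\cap L^2,\quad f\in L^1.
\end{equation}
Since $m\nabla_t\Phi=\dv\nabla\Phi-L\Phi$, it follows that $\Phi$ is tame. By the Leibniz rule and \eqref{cutoff}, an equation of the form \eqref{Lform} also holds for $g=\Phi^\dagger\Phi$, and then for $g_1=\chi g+(1-\chi)\Id$.

Rotation of $\C^n$ and multiplication of the summands $\pi^*\N_j$ by unit scalars generate a torus which preserves $(\mathcal C,G,A_G)$. Let $\bar g$ be the average of $g_1$ over this torus. On the $q$-th Fourier mode of the $(j,j')$ block, the operator $\p_\theta+\im[\operatorname{diag}(\mu_j),\cdot\,]$ has eigenvalue $\im(q+\mu_j-\mu_{j'})$. This has modulus at least $\gamma$ unless $q=0$ and $j=j'$. By \eqref{xi}, the operator differs from $\nabla_\xi$ by at most $\gamma/2$ in norm. Hence
$$\|g_1-\bar g\|_{L^2}\le C\|\nabla_\xi g_1\|_{L^2}<\infty.$$

It remains to write $\nabla_t\bar g$ in the required form. Averaging gives an equation \eqref{Lform} for $\bar g$, with invariant $U$, $W$ and $f$. On invariant sections $\nabla_\xi=\frac{\im}m[K,\cdot\,]$. So the term $\nabla_\xi W(\xi)$ is in $L^1$. The term $\nabla_\xi^2\bar g$ is $\dv_X$ of an $L^2$ form, by \eqref{KI} applied to $[K,\bar g]$. Thus $v=\nabla_t\bar g-W(\p_t)\in L^2$ satisfies
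$$(\nabla_t-m)v=\dv_XU_1+f_1,\qquad U_1\in L^2,\quad f_1\in L^1.$$
Identify the bundles at different times by parallel transport along $\p_t$. Then, as distributions,
$$v(t)=-\int_0^\infty e^{-m\tau}(\dv_XU_1+f_1)(t+\tau)\,d\tau.$$
In this gauge, \eqref{xi} shows that the connections $\nabla^X$ at times $t+\tau$ and $t$ differ by a form whose $L^2$ norm in space and $t$ is at most $C\tau$. So we may replace the divergence at time $t+\tau$ by the one at time $t$, at the cost of an $L^1$ term. This gives $\nabla_t\bar g=\dv_XU_2+f_2$ with $U_2\in L^2$ and $f_2\in L^1$.
\end{proof}

Suppose $[H']=[h']$ for an admissible HYM metric $H'$ and a flow line $h'$ with suspension $G'$. Then $G'^{-1}\Phi^*H'\to\Id$ in $L^2(Z_\tau\cap\Omega_\delta)$. The last part of Proposition \ref{comparison} gives $\Phi^*H'\sim G'$. So parts (2) and (3) of the theorem follow from the next result.

\subsubsection{Realization of a given class}

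\begin{prop}
Every element of $\mathfrak A_+$ is the class of a flow line on $\N$, and also the class of an admissible HYM metric on $\E$ near $0$.
\end{prop}
\begin{proof}
Let $\alpha\in\mathfrak S$ be uniformly positive, and let $\alpha^1,\dots,\alpha^q$ represent an orthonormal basis of $\mathfrak A\cong\mathbb R^q$. Put $\alpha_a=\alpha+\sum a_i\alpha^i$. We let $a$ range over a closed ball $\mathcal B$ about $0$, so small that the $\alpha_a$ are uniformly positive. Below, constants do not depend on $a$ or $T$, and $o_T(1)$ tends to zero as $T\to\infty$, uniformly in $a$.

For each large $T$ and for each of the two equations, we construct solutions whose classes $c_T(a)$ are continuous in $a$ and satisfy
\begin{equation}\label{goal}
c_T(a)=[\alpha]+a+o_T(1).
\end{equation}
This suffices. For large $T$, the map $a\mapsto a+[\alpha]-c_T(a)$ sends $\mathcal B$ to itself, and at a Brouwer fixed point we have $c_T(a)=[\alpha]$.

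\emph{Flow lines.} Choose a smooth $\zeta:X\to[0,1]$ which vanishes near $\underline\Sigma$ and equals $1$ outside a set of volume $1/T$. Let $h\kappa$ be a flow line with
$$\kappa(T)=\zeta\alpha_a(T)+(1-\zeta)\Id.$$
It exists because its initial mean curvature is bounded. By Lemma \ref{flowfacts}(2), $\kappa^{\pm1}$ are uniformly bounded. The same statement, applied to the flow lines for two values of $a$, shows that $c_T(a)=[\kappa]$ is continuous. Put
$$J(t)=\int_X\Tr(\kappa\alpha_a^{-1}+\kappa^{-1}\alpha_a-2\Id)\asymp\|\kappa-\alpha_a\|_{L^2(X)}^2.$$
Then $J(T)\le C/T$. There is one function $E\in L^1$ which dominates $|\nabla\alpha_a^{\pm1}|^2+|U|^2+|f|$ for all $a$, where $U,f$ are the data in \eqref{tame} for $\alpha_a^{\pm1}$. By \eqref{Q} and integration by parts,
$$J'\le\int_X\Big(-c|\nabla^X\kappa|^2+C|\nabla^X\kappa|E^{1/2}+CE\Big)\le C\int_XE.$$
So $\sup_{t\ge T}J=o_T(1)$, which gives \eqref{goal}.

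\emph{HYM metrics.} Put $\sigma=\chi(\Phi^{-1})^\dagger\alpha_a\Phi^{-1}+(1-\chi)\Id$. By Lemma \ref{classHYM}, this is a uniformly positive tame endomorphism of $(\E,H)$. Enlarge $E$ so that it also dominates $r^2$ and the corresponding data for $\sigma^{\pm1}$.

Exhaust $\{t>T\}\setminus\Sing\E$ by compact domains $M_i$ with smooth boundary. By Donaldson \cite[Theorem 1]{D2}, the equation $K=0$ on such a domain has a unique smooth solution with any given smooth boundary metric. Let $H\psi$ be the solution on $M_i$ with $\psi=\sigma$ on $\p M_i$, and extend $\psi$ by $\sigma$. By \eqref{Qell} and the maximum principle, $\psi^{\pm1}$ are bounded and Lipschitz in $a$, uniformly in $i$.

The form $Y=\Tr(\sigma^{-1}\nabla\psi+\sigma\nabla\psi^{-1})$ vanishes at every point where $\psi=\sigma$. So it is Lipschitz and supported in $M_i$. By \eqref{Qell},
$$\dv_\omega Y\ge c|\nabla\psi|_\omega^2-C|\nabla\sigma|_\omega^2.$$
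Multiply by $e^{m\min(t,t_1)}$, integrate by parts, and pass to the cylinder metric. The difference between $\omega$ and $\omega_0$ gives an error $C\int_{T<t<t_1}r|\nabla\psi|$, which we absorb. We obtain
\begin{equation}\label{flux}
\int_{T<t<t_1}\big(c|\nabla\psi|^2+Y(\p_t)\big)\le C\int_{t>T}E.
\end{equation}
Put $\mathcal J=\Tr(\psi\sigma^{-1}+\psi^{-1}\sigma-2\Id)\asymp|\psi-\sigma|^2$. Then
$$Y(\p_t)=\p_t\mathcal J-\Tr\big((\psi-\sigma)\nabla_t\sigma^{-1}+(\psi^{-1}-\sigma^{-1})\nabla_t\sigma\big).$$
Average \eqref{flux} over $t_1\in[\tau,\tau+1]$, insert \eqref{tame} for $\sigma^{\pm1}$, and integrate by parts. The resulting terms $C|\nabla\psi|E^{1/2}$ are again absorbed. Hence, for all $\tau\ge T$ and all $i$,
\begin{equation}\label{slab}
\int_{Z_\tau}\mathcal J\le C\int_{t>T}E+C\int_{Z_\tau}E^{1/2}=o_T(1).
\end{equation}

The gradient estimate in the proof of Lemma \ref{potential}, with elliptic regularity, gives interior estimates of all orders. So a subsequence in $i$ converges locally smoothly, for all $a$ at once, to HYM metrics $H^a=H\psi$. These are Lipschitz in $a$ and satisfy \eqref{slab}. Note that $\Phi^\dagger\sigma\Phi=\alpha_a$ where $\chi=1$. So $c_T(a)=[H^a]$ is continuous and satisfies \eqref{goal}, provided $H^a$ is admissible.

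\emph{Admissibility.} Since $\Tr\psi$ is bounded, \eqref{Qell} gives $\int_{B(x,\lambda)}|\nabla\psi|_\omega^2\,\omega^n\le C\lambda^{2n-2}$ for balls near $0$. The Bott-Chern formula along the path $H\psi^\tau$ reads
$$\Tr F_{H^a}^2-\Tr F_H^2=2\bp\p\int_0^1\Tr\Big(\log\psi\,\big(F_H+\bp(\psi^{-\tau}\p\psi^\tau)\big)\Big)d\tau.$$
Modulo $\bp$-exact forms, the integrand is bounded by $C(|F_H|_\omega+|\nabla\psi|_\omega^2)$. For an HYM metric, $\Tr F^2\wedge\omega^{n-2}$ is a fixed positive multiple of $|F|_\omega^2\,\omega^n$. So, for a cut-off $\zeta$ supported near $0$ and away from $\Sing\E$, and with all norms taken for $\omega$,
$$\int\zeta|F_{H^a}|^2\le\int\zeta|F_H|^2+C\int|\nabla^2\zeta|\,(|F_H|+|\nabla\psi|^2).$$
The $\epsilon$-neighborhood of $\Sing\E$ is covered by $O(\epsilon^{6-2n})$ balls of radius $\epsilon$. If we cut off at distance $\epsilon$, then by \eqref{morrey} it contributes $O(\epsilon^2)$ to the last integral. Thus $F_{H^a}$ is square integrable near $0$.
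\end{proof}

\subsubsection{Growth of holomorphic sections}

It remains to treat \eqref{ratio}. Let $G$ be the suspension of any flow line, and let $M(r)$ be the mean of $|\In(s)|_G^2$ on $\p B_r$. Since $K$ is bounded, $M$ varies by a bounded factor on dyadic intervals. For the same reason $\Delta_X|\In(s)|_G^2\ge-C|\In(s)|_G^2$, and so $|\In(s)|_G^2\le CM$. By \eqref{subexp}, $M\ge cr^{2d(s)+\gamma/2}$. Proposition \ref{Phi}(3) now gives
$$|\Phi^{-1}s-\In(s)|_G^2=o(M),\qquad|s|_H^2\le CM\qquad\text{on }\Omega_\delta.$$

The second bound extends to the horn. Indeed, for any $x$ near $0$, the function $\log^+(|s|_H^2/M(|x|))$ is subharmonic on $B(x,|x|/2)$. It is at most $C$ on $\Omega_\delta$. It is at most $Ct$ on the remaining part, which has relative volume $O(r^{4\delta})$. By the mean value inequality it is at most $C$ at $x$.

So the horn contributes $o(M)$ to the means of both $|s|_H^2$ and $|\In(s)|_G^2$. The assertions on \eqref{ratio} therefore follow from (1) and (2). This completes the proof of Theorem \ref{thm2}. \qed

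\subsection{Proof of Theorem \ref{thm3}}

We use the following theorem of Haiden, Katzarkov, Kontsevich and Pandit \cite[Theorem 5.11]{HKKP1}. Let $b_0$ be a representation of a quiver on vector spaces $V_i$, and fix masses $m_i>0$. Give the space of Hermitian metrics $q=(q_i)$ the Riemannian metric $\sum m_i\Tr(q_i^{-1}dq_i)^2$. Then every downward gradient trajectory of $|b_0|_q^2$ satisfies
\begin{equation}\label{quiver}
q(t)\asymp\bigoplus_w\ell_w(t)\,q_w
\end{equation}
in a splitting of the iterated weight filtration, with fixed metrics $q_w$. The reduction to a quiver below follows \cite{HKKP2,Lam}.

Fix $j$, and write the graded bundle of $\N_j$ as $\bigoplus\mathcal S_i\otimes V_i$. Here the $\mathcal S_i$ are distinct stable bundles, with their Hermitian-Einstein metrics \cite{UY}. Then $\N_j$ is given by an operator $\bp+b$ with $b$ strictly upper triangular. Unipotent gauge transformations, applied one diagonal at a time, achieve $\bp^*b=0$. Integrability gives
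$$b=b_0-\bp^*\mathbb G(b\wedge b),$$
where $b_0$ is harmonic and $\mathbb G$ is the Green operator. We view $b_0$ as a nilpotent representation on the $V_i$ of the quiver with arrow spaces $\operatorname{Ext}^1(\mathcal S_i,\mathcal S_{i'})$ and masses $\rk\mathcal S_i$. The recursion for $b$ terminates, so subrepresentations define subbundles of $\N_j$. Lam \cite{Lam} shows that this identifies the two iterated weight filtrations.

Each $q$ defines a Hermitian-Einstein metric $h_q$ on the graded bundle. Its connection and its elliptic constants do not depend on $q$. So $\sup|b-b_0|_q\le C|b_0|_q^2$ when $|b_0|_q\le1$. Since $\bp^*b=0$, the mean curvature of $h_q$ on $\N_j$ is
$$m\mu_j\Id+R_q+O(|b_0|_q^3),\qquad R_q=-\im\Lambda(b_0\wedge b_0^\dagger+b_0^\dagger\wedge b_0).$$
Write $R_q=R_q^0+\Delta\varphi_q$ on the graded bundle, with $R_q^0$ parallel and $\|\varphi_q\|_{C^1}\le C|b_0|_q^2$. Then $R_q^0$ is a positive constant times the gradient of $|b_0|_q^2$.

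Let $q(t)$ solve $mq^{-1}\p_tq=-R_q^0$, so that \eqref{quiver} holds. By the definition of the weight filtration, subquotients whose labels $w_1$ differ by less than one are semisimple. As $b_0$ is nilpotent, it therefore lowers $w_1$ by at least one. Hence
$$|b_0|_q^2\le Ct^{-1}(\log t)^N\le Ct^{-3/4}.$$

Let $G$ be the suspension of $e^{-\mu_jt}h_{q(t)}$. We have $\p_t(q^{-1}\p_tq)=O(|b_0|_q^4)$. The connection of $h_q$ on $\N_j$ differs from the graded one by $O(|b_0|_q)$. So \eqref{suspgen} shows that $\K_G$ is bounded, and that
$$\K_G=\dv V+O(t^{-9/8}),\qquad V\text{ horizontal},\quad|V|\le Ct^{-3/4}.$$
Take the direct sum over $j$. Propositions \ref{Phi} and \ref{comparison} give $\Phi^*H\asymp G$, which with \eqref{quiver} is the first assertion.

By Theorem \ref{thm2}(1), this $G$ is equivalent on $\Omega_\delta$ to the suspension of a flow line. We saw above that the horn is negligible in both integrals of \eqref{ratio}. So the second assertion follows by integrating the first model over $\p B_r\cap\Omega_\delta$. \qed

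\subsection{Discussion and examples}\label{examples}

Theorem \ref{thm2} reduces the asymptotics of $H$ to those of the heat flow for every reflexive sheaf. We do not give a general closed formula for the flow when the hypothesis of Theorem \ref{thm3} fails, and we do not describe $H$ inside the horn. Examples 2 and 3 show that in both cases something new happens.

\medskip\noindent\textbf{Example 1.} Take four distinct stable rank two bundles $\mathcal S_1,\dots,\mathcal S_4$ on $\C\mathbb P^2$ with $c_1=0$ and $c_2=2$. By Riemann-Roch, every $\operatorname{Ext}^1(\mathcal S_i,\mathcal S_{i'})$ is nonzero. Let $\underline\E$ be an extension of $\mathcal S_1\oplus\mathcal S_3$ by $\mathcal S_2\oplus\mathcal S_4$ in which only the component in $\operatorname{Ext}^1(\mathcal S_1,\mathcal S_4)$ vanishes. This is the zig-zag representation with equal masses of \cite[Section 2]{HKKP1}, whose labels are $(\pm\frac12,\pm\frac12)$. So for any admissible HYM metric on $\iota_*\pi^*\underline\E$, the eigenvalues relative to a pulled back metric have the four orders
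$$\Big(\log\frac1r\Big)^{\pm1/2}\Big(\log\log\frac1r\Big)^{\pm1/2}.$$
The tangent cone is the same as for the split bundle, for which all eigenvalues are bounded above and below.

\medskip\noindent\textbf{Example 2.} Let $\E$ on $\C^3$ be generated by $e_1,e_2,e_3$, with the relation $z_1e_1+z_2e_2+z_3^2e_3=0$. It is the pull-back of a semistable bundle $0\to\O\to\underline\E\to\mathcal I_x\to0$, where $x=[0:0:1]$. By \cite{CS2} its tangent cone is flat and bubbles along a line. We determine $H$ up to a bounded factor everywhere.

Put $w=|z_1|^2+|z_2|^2$, $y=|z_3|^2$ and $e=(\bar z_2e_1-\bar z_1e_2)/w$. Define a metric $G$ by
$$e\perp e_3,\qquad|e|^2=\varphi,\qquad|e_3|^2=\varphi^{-1},\qquad\varphi=\frac yw-\log w.$$
We claim that $H\asymp G$ near $0$. The Gram matrix of $e_1,e_2$ is
$$w\varphi\,\delta_{ab}+\Big(1+\frac y{w\varphi}\Big)\bar z_az_b\log w.$$
So $G$ extends across $\{w=0\}\setminus\{0\}$ with class $W^{2,q}_{loc}$ for all $q<\infty$. The generators have bounded norm and $\det G=1$, which gives the polynomial bounds.

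We have $\bp e=b\,e_3$ with $b=-z_3^2w^{-2}(\bar z_1d\bar z_2-\bar z_2d\bar z_1)$. The off-diagonal entry of $\K_G$ is a multiple of $(\bar z_1\p_{z_2}-\bar z_2\p_{z_1})(w\varphi)^{-2}$, which is zero. The function $\varphi$ is harmonic, so the diagonal entries are
$$\pm\frac{r^2}{\varphi^2}\Big(\frac{y^2}{w^3}-\sum_a|\p_{z_a}\varphi|^2\Big)=\mp\frac{r^2(3y+w)}{(y-w\log w)^2}.$$
Thus $|\K_G|\le C(1+tw/r^2)^{-2}$. This is bounded, and its integral over $S_t$ is $O(t^{-2}\log t)$. Proposition \ref{comparison} with $V=0$ proves the claim. In particular,
$$|e_3|_H^2\asymp\frac{w}{|z_3|^2+w\log(1/w)},\qquad r^{-5}\int_{\p B_r}|e_3|_H^2\asymp t^{-1}.$$
The weight filtration of the lattice $0\subset\O\subset\underline\E$ would predict $t^{-1/2}$. So Theorem \ref{thm3} fails without local freeness. By Theorem \ref{thm1}, the same change of exponent occurs for the heat flow on $\underline\E$.

\medskip\noindent\textbf{Example 3.} Replace $z_3^2$ by $z_3^3$ in Example 2. Now $\underline\E$ is an extension of $\mathcal I_x(-1)$ by $\O$. An elementary modification along $D$ gives an optimal extension, whose restriction to $D$ is an extension of $\O$ by $\mathcal I_x$. Hence $\N=\O^{\oplus2}$, and $\mathcal C$ is trivial. On the other hand, $\E|_{S^5}$ is the pull-back, by a map of degree three, of the bundle associated to $SU(3)\to S^5$. It therefore represents the nonzero element of $\pi_4(U(2))=\mathbb Z/2$. So there is not even a continuous isomorphism $\mathcal C\to\E$ on a punctured ball.

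\end{document}
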